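\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\title[Global Khovanskii-Teissier inequalities]{Concave elliptic equations, subvarieties, and global Khovanskii-Teissier inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ddb}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\lc}{\underline{c}}
\newcommand{\uc}{\overline{c}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sol}{\operatorname{Sol}}
\newcommand{\Vr}{V_{\rm reg}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}
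\renewcommand{\phi}{\varphi}

\begin{document}

\begin{abstract}
Collins showed that a concave elliptic operator on a compact Hermitian manifold defines a locally concave function on the classes in which the associated equation is solvable. We extend this function in two ways to a concave function on all classes. On a K\"ahler manifold we prove, for every concave operator, that on admissible classes the smaller extension is the minimum of the larger one over all subvarieties. This gives Khovanskii-Teissier inequalities with no solvability hypothesis, and a Nakai-Moishezon type criterion for equations with no polynomial structure.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the concave functions on cohomology that come from elliptic equations, and about what becomes of them in classes where the equation has no solution. The model is the function $\alpha\mapsto(\int_X\alpha^n)^{1/n}$ on the K\"ahler cone of a compact K\"ahler manifold. Its concavity is a form of the Khovanskii-Teissier inequalities, and Demailly \cite{Dem} deduced it from Yau's theorem \cite{Y} and the concavity of $\det^{1/n}$.

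Collins \cite{Col} found the general principle behind this argument. Let $F$ be a concave elliptic operator on a compact Hermitian manifold $(X,\omega)$, and let $\Sol$ be the set of classes containing an admissible solution of $F(\alpha)=c$ for some constant $c$. Then $\Sol$ is open, the constant depends only on the class, and its second derivative along any line is nonpositive \cite[Theorem 2.13]{Col}. This is a local statement, because $\Sol$ need not be convex. It also says nothing about the other classes. Even when $c$ is given on $\Sol$ by intersection numbers, the same expression can fail to be concave elsewhere. Both phenomena occur for the $J$-equation; see Remark~\ref{rk: sharp}.

We consider instead the two quantities
\[
\lc([\alpha])=\sup_{\alpha'\in[\alpha]}\min_X F(\alpha'),\qquad
\uc([\alpha])=\inf_{\alpha'\in[\alpha]}\max_X F(\alpha').
\]
Theorem~\ref{thm: concave} shows that both are concave on the space of all classes, and that both equal $c$ on $\Sol$. It also determines the cases of equality, including for the equations with gradient terms, where \cite{Col} does not treat them. For the operators studied by Guo-Song \cite{GS}, $\uc$ is their sup-slope, which is therefore concave.

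Our main result, Theorem~\ref{thm: main}, accounts for the difference between the two extensions. On a subvariety $V\subset X$ there is an induced operator, obtained by sending the normal eigenvalues to $+\infty$, and hence a number $\uc_V([\alpha])$. If $\omega$ is K\"ahler we prove that
\begin{equation}\label{eq: intro}
\lc([\alpha])=\min_{V\subset X}\uc_V([\alpha])
\end{equation}
for every concave elliptic operator and every admissible form $\alpha$, closed or not. More generally, subvarieties are the only obstructions to finding a representative of $[\alpha]$ with eigenvalues in a given open, convex, symmetric set stable under adding positive vectors. For Hessian quotients the minimum in \eqref{eq: intro} can be computed by intersection numbers. For instance, we find that
\[
\alpha\longmapsto\min_{V\subset X}\frac{\int_V\alpha^{q}}{q\int_V\alpha^{q-1}\wedge\omega},\qquad q=\dim V,
\]
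is concave on the whole K\"ahler cone.

Criteria involving subvarieties go back, in the K\"ahler setting, to Demailly-P\u{a}un \cite{DP}. They were proved for the $J$-equation and its relatives by G.~Chen \cite{GC}, Datar-Pingali \cite{DaP} and Song \cite{So}. Chen-Nie-Xu \cite{CNX}, on projective manifolds, and Fu-Li-Zhang-Zhang \cite{FLZZ}, on K\"ahler manifolds, treated the equations $\sum_k c_k\alpha^k\wedge\omega^{n-k}=0$ attached to right-Noetherian polynomials. The latter paper proves Sz\'ekelyhidi's conjecture \cite{Sze} on Hessian quotients. Unstable classes for these equations are studied by Chen-Liu-Nie-Qu \cite{CLNQ}. In all of these works the integral of the equation is cohomological, and one works with quasi-plurisubharmonic potentials, to which Siu's theorem \cite{Siu} applies. For a general concave operator there are no such integrals, and weak subsolutions need not be quasi-plurisubharmonic, so it is not clear where a subvariety should come from.

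We find it as follows. If there is no smooth subsolution, Perron's method gives a supersolution $w$ with values in $[0,+\infty]$. Let $V$ be a component of the Zariski closure of $\{w<\infty\}$. If $V$ were not an obstruction it would carry a weak strict subsolution, and doubling the variables shows that this has logarithmic poles along $\{w<\infty\}$. The key step is to transfer these poles to a quasi-plurisubharmonic function, by means of a Monge-Amp\`ere envelope. Siu's theorem then contradicts Zariski density.

The K\"ahler condition is used only in the transfer step. That step is not needed when the admissible eigenvalues are bounded below, and then \eqref{eq: intro} holds on every compact Hermitian manifold. We do not know whether it holds for all operators on non-K\"ahler manifolds.

\section{Global Khovanskii-Teissier inequalities}

We first fix the setting, which is that of \cite{Col}. Let $(X,\omega)$ be a compact, connected Hermitian manifold of dimension $n$, and let $\Gamma_n$ be the positive orthant. A set $\Gamma\subset\R^n$ will be called {\em elliptic} if it is nonempty, open, convex and symmetric, and $\Gamma+\overline{\Gamma}_n\subset\Gamma$. A {\em concave elliptic operator} is a smooth, symmetric, concave function $f$ on an elliptic set $\Gamma$, with $\partial f/\partial\lambda_i>0$.

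For a real $(1,1)$ form $B$, let $\lambda(B)$ be its eigenvalues with respect to $\omega$, in increasing order. We write $B\in\Gamma$, and call $B$ {\em admissible}, if $\lambda(B)\in\Gamma$. Put $f=-\infty$ outside $\Gamma$ and $\mathbf{1}=(1,\ldots,1)$, and define
\begin{equation}\label{eq: closure}
F(B)=\lim_{t\downarrow0}f(\lambda(B)+t\mathbf 1)\in[-\infty,\infty).
\end{equation}
Then $F$ is concave, nondecreasing and upper semicontinuous on all forms, and equals $f(\lambda(B))$ on admissible ones.

An {\em ansatz} is a smooth linear bundle map $W:\Lambda^1_\R\to\Lambda^{1,1}_\R$. The $W$-class of a smooth real $(1,1)$ form $\alpha$ is
\[
[\alpha]=\{\alpha+\ddb\phi+W(d\phi):\phi\in C^\infty(X,\R)\}.
\]
A class is admissible if it contains an admissible form. It belongs to $\Sol$ if it contains an admissible form on which $F$ is a constant $c$.

\begin{defn}
For any $W$-class we set
\[
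\lc([\alpha])=\sup_{\alpha'\in[\alpha]}\inf_X F(\alpha'),\qquad
\uc([\alpha])=\inf_{\alpha'\in[\alpha]}\max_X F(\alpha').
\]
\end{defn}

In an admissible class the supremum may be taken over admissible forms, as one sees by taking convex combinations with a fixed one. Any two representatives $\alpha',\alpha''$ of a class satisfy $\alpha'\leq\alpha''$ at some point, namely at a maximum of the difference of their potentials. Hence
\begin{equation}\label{eq: order}
\lc\leq\uc,\qquad\text{and}\qquad \lc=\uc=c\ \text{ on }\Sol.
\end{equation}

To study $\uc$ we linearize. A {\em majorant} is a smooth family of affine functions $P(B)=a^{i\bar j}B_{i\bar j}+b$ on the fibers of $\Lambda^{1,1}_\R$, with $(a^{i\bar j})>0$ and $P\geq F$. It determines the elliptic operator $L\phi=a^{i\bar j}(\phi_{i\bar j}+W(d\phi)_{i\bar j})$. By the Fredholm alternative and the Krein-Rutman theorem there is a smooth, positive probability measure $\nu$ such that $L\phi=h$ is solvable if and only if $\int_Xh\,d\nu=0$. Thus
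\[
I_P([\beta])=\int_XP(\beta)\,d\nu
\]
is a well-defined affine function of the class. The next lemma is in the spirit of Lamari's duality \cite{Lam} between positive currents and Gauduchon metrics.

\begin{lem}\label{lem: dual}
We have $\uc=\inf_PI_P$, the infimum being over all majorants.
\end{lem}
\begin{proof}
Every class $[\beta]$ contains a form $\beta'$ with $P(\beta')\equiv I_P([\beta])$. Since $F\leq P$, this gives $\uc\leq I_P$.

Conversely, suppose that $\max_XF(\beta)<s$, and fix $x\in X$. An upper semicontinuous concave function is the infimum of the affine functions above it. So there is an affine $P_x\geq F$ on the fiber at $x$ with $P_x(\beta(x))<s$. Its linear part is semipositive because $F$ is nondecreasing. We make it positive by averaging $P_x$, with a small weight, with a tangent plane of $F$ at an admissible form. Extend $P_x$ by keeping its coefficients constant in a local unitary frame. Then $P_x\geq F$ and $P_x(\beta)<s$ near $x$. A partition of unity gives a majorant $P$ with $P(\beta)<s$ on $X$, and so $I_P([\beta])<s$.
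\end{proof}

\begin{thm}\label{thm: concave}
Let $(X,\omega)$ be compact Hermitian, $(f,\Gamma)$ a concave elliptic operator, and $W$ any ansatz.
\begin{itemize}
\item[(i)] The functions $\lc$ and $\uc$ are concave on the space of all $W$-classes. They are finite on admissible classes and equal to $c$ on $\Sol$.
\item[(ii)] Let $\alpha$ be an admissible solution of $F(\alpha)=c$. Every class $[\beta]$ contains a unique form $\beta'$ for which $DF(\alpha)\beta'$ is a constant $\dot c$. For every $t\in\R$,
\begin{equation}\label{eq: tangent}
\uc([\alpha+t\beta])\leq c+t\dot c,
\end{equation}
with equality if and only if $F(\alpha+t\beta')\equiv c+t\dot c$.
\item[(iii)] In the setting of {\rm (ii)}, $\dot c$ is the derivative of $c([\alpha+t\beta])$ at $t=0$, and
\[
\frac{d^2}{dt^2}\Big|_{t=0}c([\alpha+t\beta])=\int_XD^2F(\alpha)(\beta',\beta')\,d\nu
\]
for a smooth positive measure $\nu$ independent of $\beta$. In particular the second derivative vanishes if and only if $D^2F(\alpha)(\beta',\beta')\equiv0$.
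\end{itemize}
\end{thm}
\begin{proof}
The concavity of $\lc$ is Demailly's argument: take convex combinations of representatives and use the concavity of $F$. The concavity of $\uc$ follows from Lemma~\ref{lem: dual}. The rest of (i) follows from \eqref{eq: order}.

For (ii), let $L$ and $\nu$ correspond to the majorant $P(B)=c+DF(\alpha)(B-\alpha)$. The form $\beta'$ is found by solving a linear equation for $L$, and it is unique by the strong maximum principle. Since $F(\alpha+t\beta')\leq P(\alpha+t\beta')=c+t\dot c$, we get \eqref{eq: tangent}. If $F(\alpha+t\beta')\equiv c+t\dot c$, then equality holds because $\lc\leq\uc$. Otherwise $F(\alpha+t\beta')<c+t\dot c$ on the closure of some ball $U$. Choose $\chi$ with $L\chi<0$ outside $U$, which is possible since $\nu(U)>0$. For small $s>0$ we have
\[
F\big(\alpha+t\beta'+s(\ddb\chi+W(d\chi))\big)<c+t\dot c
\]
on $\overline U$ by upper semicontinuity, and outside $U$ because $F\leq P$. So \eqref{eq: tangent} is strict.

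For (iii), the implicit function theorem gives solutions $\alpha_t=\alpha+t\beta+\ddb\phi_t+W(d\phi_t)$ of $F(\alpha_t)=c(t)$, smooth in $t$ near $0$; see \cite[Lemma 2.12]{Col}. Differentiating once shows that $\dot\alpha_0=\beta'$ and $c'(0)=\dot c$. Differentiating again gives $c''(0)=L\ddot\phi_0+D^2F(\alpha)(\beta',\beta')$, which we integrate against $\nu$.
\end{proof}

From now on $W=0$, and we write $\alpha_\phi=\alpha+\ddb\phi$.

\begin{ex}[The sup-slope]\label{ex: GS}
Call $(f,\Gamma)$ {\em standard} if $\Gamma\neq\R^n$ is a cone, $f$ is positive and extends continuously by $0$ to $\partial\Gamma$, and $f(R\lambda)\to\infty$ as $R\to\infty$ for each $\lambda\in\Gamma$. Let $f_\infty(\lambda)$ be the limit of $f$ as the largest entry of $\lambda$ tends to $+\infty$. This is either identically $+\infty$, or a symmetric, concave, nondecreasing function on $\Gamma$. The {\em sup-slope} $\sigma$ of an admissible class is the infimum of $\max_XF$ over its {\em admissible} representatives. Using the estimates of \cite{Sze}, Guo-Song \cite[Theorem 1.2]{GS} prove for standard operators that an admissible class lies in $\Sol$ if and only if it has an admissible representative with $f_\infty>\sigma$ on $X$.

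\begin{cor}\label{cor: GS}
For a standard operator, $\sigma=\uc$ on admissible classes. In particular the sup-slope is concave.
\end{cor}
\begin{proof}
Clearly $\uc\leq\sigma$. For $s>0$ the operator
\begin{equation}\label{eq: perturb}
f^{(s)}=f+s\sqrt{f\cdot(\lambda_1+\cdots+\lambda_n)}
\end{equation}
is standard, with $f^{(s)}_\infty\equiv+\infty$. So the class contains an admissible solution $\alpha_s$ of $F^{(s)}(\alpha_s)=c_s$, and $\sigma\leq c_s$. Any representative $\alpha'$ satisfies $\alpha'\geq\alpha_s$ at some point, whence $c_s\leq\max_XF(\alpha')+C(\alpha')s$. Let $s\to0$.
\end{proof}
\end{ex}

\section{Obstructions from subvarieties}

We now turn to \eqref{eq: intro}. By a {\em subvariety} we mean an irreducible analytic subset $V\subset X$ of dimension $q\geq1$, possibly $X$ itself. Eigenvalues of forms on $\Vr$ are taken with respect to $\omega|_V$.

If $\cC\subset\R^n$ is an elliptic set, its projection $\cC_q\subset\R^q$ is again elliptic. It consists of the $\lambda$ with $(\lambda,R,\ldots,R)\in\cC$ for large $R$. Let $T$ be a complex $q$-plane and $\Pi\geq0$ a form with kernel $T$. Then
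\begin{equation}\label{eq: restrict}
B\in\cC\ \Longrightarrow\ B|_T\in\cC_q\ \Longrightarrow\ B+N\Pi\in\cC\ \text{ for large }N.
\end{equation}
Indeed, on $T\oplus T^\perp$ we have $B-\epsilon\omega\leq B|_T\oplus R\omega$ for large $R$, and $B+N\Pi\geq(B|_T-\epsilon\omega)\oplus R\omega$ for $N$ large in terms of $\epsilon$ and $R$.

\begin{defn}
Let $\alpha$ be a smooth real $(1,1)$ form and $V$ a subvariety.
\begin{itemize}
\item[(i)] Let $f_q(\lambda)=\lim_{R\to\infty}f(\lambda,R,\ldots,R)\in[-\infty,+\infty]$ for $\lambda\in\R^q$, and define $F_V$ from $f_q$ as in \eqref{eq: closure}. We set
\[
\uc_V([\alpha])=\inf\Big\{\sup_{\Vr}F_V(\alpha_\phi):\phi\in C^\infty(\Vr)\text{ bounded}\Big\}.
\]
In particular $\uc_X=\uc$.
\item[(ii)] We call $V$ an {\em obstruction} for $(\alpha,\cC)$ if for every $\eta>0$ there is a bounded $\phi\in C^\infty(\Vr)$ such that $\alpha_\phi-\eta\omega\notin\cC_q$ at every point of $\Vr$.
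\end{itemize}
\end{defn}

Our aim is to show that an obstruction exists whenever $[\alpha]$ has no representative in $\cC$. We fix $\alpha$ and $\cC$, and prepare the proof with six lemmas. When $\cC_q\neq\R^q$ we use the gauge
\[
g(B)=\sup\{t:B-t\omega\in\cC_q\}.
\]
It is finite, concave and nondecreasing, and $g(B+t\omega)=g(B)+t$. Moreover $B\in\cC_q$ if and only if $g(B)>0$.

\begin{lem}\label{lem: p}
If $\cC_q\neq\R^q$, there is an integer $1\leq p\leq q$ such that
\begin{itemize}
\item[(a)] $g(B)\leq\frac1p(\lambda_1(B)+\cdots+\lambda_p(B))+C\leq\frac1q\tr_\omega B+C$ for all $B$;
\item[(b)] for each $N$ there is an $R$ such that $B\geq-N\omega$ and $B\notin\cC_q$ imply $\lambda_p(B)\leq R$.
\end{itemize}
\end{lem}
\begin{proof}
The sum of all entries is bounded below on $\cC_q$. Otherwise, averaging over permutations would give $-N\mathbf1\in\cC_q$ for all $N$. Let $p\geq1$ be the least integer for which the sum of the $p$ smallest entries is bounded below on $\cC_q$. Then (a) holds since $B-g(B)\omega\in\overline{\cC_q}$. By minimality, and by averaging over permutations of the first $p-1$ entries, $\cC_q$ contains a point $(-N,\ldots,-N,R,\ldots,R)$ with $p-1$ entries equal to $-N$. This gives (b).
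\end{proof}

We say that $\psi$ {\em touches $w$ from below} at $x$ if $\psi\leq w$ near $x$ and $\psi(x)=w(x)$. We will deduce closed conditions on $\ddb\psi(x)$ for smooth $\psi$. They then hold for any $\psi$ with a second order Taylor expansion at $x$, since one can test with the Taylor polynomial minus $\epsilon|z|^2$. The next lemma uses Perron's method and relaxed limits, as in \cite{CIL}.

\begin{lem}\label{lem: w}
Suppose that no representative of $[\alpha]$ lies in $\cC$ at every point. Then there are a subvariety $V$, a proper analytic subset $Z\subset V$ containing the singular set, and a lower semicontinuous function $w:V^\circ=V\setminus Z\to[0,+\infty]$ such that
\begin{itemize}
\item[(a)] $\{w<\infty\}$ is contained in no proper analytic subset of $V$;
\item[(b)] if $\psi$ touches $w$ from below at $y\in V^\circ$, then $\alpha_\psi(y)\notin\cC_q$.
\end{itemize}
\end{lem}
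\begin{proof}
Let $G$ be the gauge of $\cC$, and put
\[
\mathcal F_j=\{\phi\in C^\infty(X):G(\alpha_\phi)>\phi/j\},\qquad w_j=\sup_{\phi\in\mathcal F_j}\phi.
\]
The family $\mathcal F_j$ contains all very negative constants, and it is bounded above by the maximum principle. Since $G$ is concave and nondecreasing, a regularized maximum of two members, with a small enough parameter, is again a member. Hence a continuous function which is less than $w_j$ on a compact set is less than some $\phi\in\mathcal F_j$ there. In particular $\min w_j\leq0$, for a positive $\phi\in\mathcal F_j$ would have $\alpha_\phi\in\cC$.

Let $\psi$ touch $w_j$ from below at $x$. We claim that $G(\alpha_\psi)\leq w_j/j$ at $x$. If not, take coordinates centered at $x$. For small $r,\tau>0$ the function $\psi'=\psi+\tau(r^2/2-|z|^2)$ satisfies $G(\alpha_{\psi'})>\psi'/j$ on $\{|z|\leq r\}$. It is less than $w_j$ on $\{|z|=r\}$, hence less than some $\phi\in\mathcal F_j$ there. The regularized maximum of $\phi$ and $\psi'$, extended by $\phi$, lies in $\mathcal F_j$ and exceeds $w_j$ at $x$. This is a contradiction.

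Let $\hat w_j=w_j-\min w_j\geq w_j$, and set $w(x)=\liminf_{j\to\infty,\,x'\to x}\hat w_j(x')$. This function is lower semicontinuous and nonnegative, and it vanishes somewhere. Suppose that $\psi$ touches $w$ from below at $x$. Along a subsequence, $\hat w_j-\psi+|z|^4$ has local minima at points $x_j\to x$ with $\hat w_j(x_j)\to w(x)$. The claim then gives $G(\alpha_\psi(x))\leq0$, that is, $\alpha_\psi(x)\notin\cC$.

Let $\hat V$ be the smallest analytic set containing $\{w<\infty\}$. Take $V$ to be an irreducible component of $\hat V$, and $Z=V\cap\hat V_{\rm sing}$. Then (a) holds by minimality. Near $y\in V^\circ$ write $V=\{z''=0\}$, so that $w=+\infty$ where $z''\neq0$. If $\psi$ touches $w|_V$ from below at $y$, then $\psi(z')+N|z''|^2$ touches $w$ from below for every $N$. By \eqref{eq: restrict} this proves (b). It also shows that $V$ is not a point.
\end{proof}

We will have to compare the tangent spaces of $V$ at nearby points, although the curvature of $V$ may be unbounded. Fix an isometric embedding $\iota$ of $X$ in a Euclidean space, and let $\Theta(x,y)=|\iota(x)-\iota(y)|^2$. We regard $(1,1)$ forms as Hermitian quadratic forms.

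\begin{lem}\label{lem: res}
Let $V$ be a subvariety and $Z\subset V$ a proper analytic subset containing the singular set. There are a resolution $\pi:Y\to V$, which is an isomorphism over $V^\circ=V\setminus Z$, and a smooth function $\rho\leq-1$ on $V^\circ$, with the following properties.
\begin{itemize}
\item[(a)] $E=\pi^{-1}(Z)$ is a simple normal crossing divisor, and $\rho$ has a logarithmic pole along each of its components. The form $\theta=\omega+\ddb\rho$ extends to a Hermitian metric on $Y$, which is K\"ahler if $\omega$ is.
\item[(b)] There are constants $C,m$ such that, if $x,y\in V^\circ$ and $\Theta=\Theta(x,y)\leq C^{-1}e^{m\rho(x)}$, then some $\omega$-unitary map $A:T_xV\to T_yV$ satisfies, for all $\xi$,
\[
(\ddb\Theta)(\xi\oplus A\xi)\leq C\,\Theta\,\theta(\xi),\qquad|\alpha(A\xi)-\alpha(\xi)|\leq C\,\Theta^{1/2}\theta(\xi).
\]
\end{itemize}
\end{lem}
\begin{proof}
By Hironaka's theorem, a sequence of blow-ups with centers over $Z$ gives a smooth $Y$ on which $E$ has simple normal crossings and the Gauss map $x\mapsto T_xV\in{\rm Gr}(q,TX)$ is holomorphic. There is an effective divisor $E'$ with support $E$ such that $-E'$ is $\pi$-ample. For a suitable metric on $\mathcal O(E')$, a small multiple of $\log|s_{E'}|^2$, minus a constant, gives (a). Note that $\omega\leq C\theta$.

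For (b), cover $X$ by finitely many charts in which the ideal of $V$ has finitely many generators. After an affine change of one chart we may assume that $x=0$, that $\omega(x)$ is the standard form, and that $T_xV=\mathbb C^q\times0$. The minors of size $n-q$ of the Jacobian of the generators have no common zero on $Y\setminus E$. By the Nullstellensatz, one of them has modulus at least $C^{-1}e^{m'\rho(x)}$ at $x$, for a fixed $m'$. Apply the implicit function theorem to the corresponding $n-q$ generators. In a product of balls of radius $r=C^{-1}e^{m'\rho(x)}\leq1/2$, with a larger $C$, their zero set is the graph of a holomorphic map $h$ with $h(0)=0$, $dh_0=0$ and $|h|\leq r$. This graph is connected and has dimension $q$, so it coincides with $V$ there.

Choose $C,m$ so that the hypothesis implies $|y|\leq r^2$, and write $y=(s,h(s))$. The Cauchy estimates $|d^2h|\leq C/r$ and $|d^3h|\leq C/r^2$ give
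\[
\|dh_s\|^2\leq C|s|,\qquad |dh_s\xi|\leq|s|\big(\|d^2h_0(\xi,\cdot)\|+C|\xi|\big).
\]
Now $d^2h_0(\xi,\cdot)$ is the derivative of the Gauss map in the direction $\xi$. As this map is smooth on $Y$, we get $|dh_s\xi|\leq C|s|\,\theta(\xi)^{1/2}$. The map $S\xi=(\xi,dh_s\xi)$ from $T_xV$ to $T_yV$ satisfies $S^*S=1+O(|s|)$, the adjoint being taken with respect to $\omega$. So the unitary map $A=S(S^*S)^{-1/2}$ satisfies, in the chart,
\[
|A\xi-\xi|\leq C|x-y|\,\theta(\xi)^{1/2}.
\]
This gives the second inequality. For the first, note that $\Theta$ vanishes to second order on the diagonal, and so do its derivatives along the constant vector fields $\xi\oplus\xi$. Therefore
\[
(\ddb\Theta)(\xi\oplus A\xi)\leq C\big(|x-y|^2|\xi|^2+|A\xi-\xi|^2\big)\leq C\,\Theta\,\theta(\xi).\qedhere
\]
\end{proof}

The function $\rho$ also gives a maximum principle on $V$. Let $\phi\in C^\infty(\Vr)$ be bounded, and let $\psi\in C^\infty(X)$ and $\eta>0$. Then $\phi-\psi-\eta\rho$ has a minimum in $V^\circ$. Since $\ddb\rho\geq-\omega$,
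\begin{equation}\label{eq: maxV}
\alpha_\phi\geq(\alpha_\psi-\eta\omega)|_V\quad\text{at some point of }V^\circ.
\end{equation}

Next we regularize $w$ by an infimal convolution with a logarithmic kernel. As in Demailly's regularization of currents \cite{Dem2}, the loss is proportional to the coefficient of the logarithm.

\begin{lem}\label{lem: H}
Let $V,Z,w$ be as in Lemma~\ref{lem: w}. Then $\cC_q\neq\R^q$. For every $\delta>0$ there are $\kappa,C_0>0$ such that the functions
\[
H_\epsilon(x)=\inf_{y\in V^\circ}\big\{w(y)-\delta\rho(y)-\delta\rho(x)+\kappa\log(\epsilon+\Theta(x,y))\big\},\qquad0<\epsilon<1,
\]
have the following properties.
\begin{itemize}
\item[(a)] $H_\epsilon$ is continuous on $V^\circ$, and $H_\epsilon\geq\kappa\log\epsilon-\delta\rho$. The bound $\ddb H_\epsilon\leq C_\epsilon\omega$ holds in the sense of currents, and also for functions touching $H_\epsilon$ from below.
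\item[(b)] If $\psi$ touches $H_\epsilon$ from below at $x$, and $H_\epsilon(x)<-C_0$, then $g(\alpha_\psi+\frac\delta2\theta)\leq2\delta$ at $x$.
\end{itemize}
\end{lem}
\begin{proof}
The function $w-\delta\rho$ is lower semicontinuous and tends to $+\infty$ at $Z$. Lemma~\ref{lem: w}(b), applied at its minimum, shows that $\cC_q\neq\R^q$. For the same reason the infimum defining $H_\epsilon$ is attained. Part (a) holds because $-\ddb\rho\leq\omega$, and the functions $\log(\epsilon+\Theta(\cdot,y))$ are bounded in $C^2(X)$ uniformly in $y$.

For (b), let $y$ realize the infimum at $x$. Since $w-\delta\rho\geq0$, we have
\[
\Theta(x,y)\leq e^{-C_0/\kappa}e^{(\delta/\kappa)\rho(x)}.
\]
With $C,m$ from Lemma~\ref{lem: res}, choose $\kappa$ so that $\delta/\kappa\geq m$ and $C\kappa\leq\delta/4$. Then choose $C_0$ so large that Lemma~\ref{lem: res}(b) applies and $C\Theta^{1/2}\leq\delta/4$. Let $\tau$ be a local biholomorphism of $V^\circ$ with $\tau(y)=x$ and $d\tau_y=A^{-1}$. By the definition of $H_\epsilon$, the function
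\[
\Psi(y')=\psi(\tau y')+\delta\rho(y')+\delta\rho(\tau y')-\kappa\log(\epsilon+\Theta(\tau y',y'))
\]
touches $w$ from below at $y$. Hence $g(\alpha_\Psi(y))\leq0$. On the other hand, $\ddb\log(\epsilon+\Theta)\leq\ddb\Theta/(\epsilon+\Theta)$ and $\tau$ is holomorphic. So on $T_xV$,
\[
A^*\alpha_\Psi\geq\alpha_\psi-\delta\omega+\delta(\theta-\omega)-C\kappa\theta-C\Theta^{1/2}\theta\geq\alpha_\psi+\tfrac\delta2\theta-2\delta\omega.
\]
As $A$ is unitary, (b) follows.
\end{proof}

A subvariety which is not an obstruction carries approximate subsolutions.

\begin{lem}\label{lem: v}
Suppose that $\cC_q\neq\R^q$ and that $V$ is not an obstruction. Then there are $\eta,C>0$ and $C^2$ functions $v_j\leq0$ on $\Vr$, for an infinite set of integers $j$, with the following properties. The $v_j$ converge in $L^1_{loc}$ and almost everywhere to a function $v$. The functions $T_j=\tr_\omega\alpha_{v_j}+C$ are nonnegative and bounded in $L^1_{loc}$. Finally,
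\begin{gather}
g(\alpha_{v_j})\geq\eta+(v_j-T_j)/j,\label{eq: sub}\\
\ddb v_j\wedge\omega^{p-1}\geq-(C+T_j/j)\,\omega^p.\label{eq: ppsh}
\end{gather}
\end{lem}
\begin{proof}
Consider on $\Vr$ the equation
\begin{equation}\label{eq: discount}
g(\alpha_u)+\tfrac1j\tr_\omega\alpha_u=\tfrac1ju.
\end{equation}
It is concave and locally uniformly elliptic in the real Hessian of $u$. The eigenvalues of $\alpha|_V$ are bounded, so the constants $-Cj$ and $Cj$ are a subsolution and a supersolution. Solve the Dirichlet problem with zero boundary values on an exhaustion of $\Vr$ by smooth domains, or solve the equation on $V$ itself if $V$ is smooth. The interior Evans-Krylov estimates \cite{CC} give in the limit a $C^2$ solution $u_j$ with $|u_j|\leq Cj$.

By \eqref{eq: discount} and Lemma~\ref{lem: p}(a), we have $\tr_\omega\alpha_{u_j}\geq-C$. For the same reason, any $p$ eigenvalues of $\ddb u_j+(C+T_j/j)\omega$ have nonnegative sum. The product of such a form with $\omega^{p-1}$ is a positive $(p,p)$ form, as one sees by diagonalizing. This is \eqref{eq: ppsh} for $v_j=u_j-\sup u_j$.

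Since $V$ is not an obstruction, there is an $\eta>0$ such that every bounded $C^2$ function $\phi$ has $g(\alpha_\phi)>\eta$ somewhere. Here we pass from smooth to $C^2$ functions by approximation, after decreasing $\eta$. Applied to $u_j$, this gives $\sup u_j\geq j\eta-C$, and \eqref{eq: sub} follows.

It remains to prove compactness. We have $\sup v_j=0$ and $\Delta_\omega v_j\geq-C$ on the connected manifold $\Vr$. So either a subsequence converges in $L^1_{loc}$, or $v_j\to-\infty$ locally uniformly. The mean curvature of a complex submanifold of $X$ is bounded in terms of the torsion of $\omega$, so $\iota(\Vr)$ has bounded mean curvature. The Michael-Simon inequality \cite{MS} therefore gives
\[
\|h\|_{L^{2q/(2q-1)}}\leq C(\|\nabla h\|_{L^1}+\|h\|_{L^1})
\]
for compactly supported Lipschitz functions $h$ on $\Vr$. Also $V$ has finite volume, and $\Delta_\omega$ differs from a multiple of the Riemannian Laplacian by a bounded vector field. For $0<t<1$, the function $h=(v_j+N+t\rho)^+$ has compact support and satisfies $\Delta_\omega h\geq-C$. Moser iteration gives $\sup h\leq C(1+\|h\|_{L^2})$. Letting $t\to0$,
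\[
N\leq C\big(1+\|(v_j+N)^+\|_{L^2}\big),
\]
with $C$ independent of $j$ and $N$. For $N>C$ this excludes $v_j\to-\infty$. The $T_j$ are nonnegative and converge as distributions, so they are bounded in $L^1_{loc}$.
\end{proof}

The last lemma is essentially Berman's estimate for envelopes \cite{Ber}. We include the argument, since our obstacle has only a one-sided bound.

\begin{lem}\label{lem: env}
Let $(Y,\vartheta)$ be compact K\"ahler of dimension $q$, and let $h$ be continuous with $\ddb h\leq C\vartheta$. There is a $\vartheta$-plurisubharmonic function $Q$ with $\min h\leq Q\leq h$, such that $\vartheta_Q=\vartheta+\ddb Q$ has bounded coefficients and $\vartheta_Q^q=0$ on $\{Q<h\}$.
\end{lem}
\begin{proof}
By Richberg's theorem there are smooth $h_i\to h$ uniformly with $\ddb h_i\leq(C+1)\vartheta$. By the Aubin-Yau theorem \cite{Y} we can solve $\vartheta_{Q_i}^q=e^{i(Q_i-h_i)}\vartheta^q$ for each integer $i\geq1$. The maximum principle gives $\min h_i\leq Q_i\leq\max h_i$. Put $S=\tr_\vartheta\vartheta_{Q_i}$. The Aubin-Yau inequality gives
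\[
\Delta_{\vartheta_{Q_i}}(\log S-bQ_i)\geq i(1-C'/S)-bq,
\]
where $b$ depends only on the curvature of $\vartheta$, and $C'$ is independent of $i$. For $i\geq2bq$ it follows that $S\leq2C'$ at the maximum of $\log S-bQ_i$. So $S$ is uniformly bounded, and a subsequence of the $Q_i$ converges uniformly to a function $Q$. The densities $e^{i(Q_i-h_i)}$ are bounded, so $Q\leq h$. They tend to zero on $\{Q<h\}$, so $\vartheta_Q^q$ vanishes there.
\end{proof}

We can now prove the main theorem. An elliptic set is {\em bounded below} if it is contained in $\Gamma_n-N\mathbf1$ for some $N$.

\begin{thm}\label{thm: main}
Let $(X,\omega)$ be a compact K\"ahler manifold, and $\alpha$ a smooth real $(1,1)$ form, not necessarily closed.
\begin{itemize}
\item[(i)] Let $\cC$ be any elliptic set. Then $[\alpha]$ has a representative lying in $\cC$ at every point if and only if no subvariety is an obstruction for $(\alpha,\cC)$.
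\item[(ii)] Let $(f,\Gamma)$ be any concave elliptic operator. If $[\alpha]$ is admissible, then
\[
\lc([\alpha])=\min_V\uc_V([\alpha]),
\]
where $V$ ranges over all subvarieties, and the minimum is attained. In particular this minimum is a concave function on the admissible classes, equal to $c$ on $\Sol$.
\end{itemize}
The same statements hold on any compact Hermitian manifold if $\cC$, respectively $\Gamma$, is bounded below.
\end{thm}
\begin{proof}
If $\alpha_\psi\in\cC$ everywhere, then $\alpha_\psi-2\eta\omega\in\cC$ for small $\eta$. By \eqref{eq: restrict} and \eqref{eq: maxV} there is no obstruction.

Suppose now that there is no such representative, and take $V,Z,w$ from Lemma~\ref{lem: w}. We assume that $V$ is not an obstruction and seek a contradiction. Take $\eta$ and $v_j$ from Lemma~\ref{lem: v}, and $H_\epsilon$ from Lemma~\ref{lem: H} with $\delta=\eta/4$. It suffices to prove the following assertion.
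\begin{itemize}
\item[$(*)$] There is a quasi-plurisubharmonic function on $Y$ whose Lelong numbers at the points of $\{w<\infty\}\subset V^\circ$ have a positive lower bound.
\end{itemize}
Indeed, by Siu's theorem \cite{Siu}, the points where the Lelong number is at least a given positive constant form a proper analytic subset of $Y$. Its image under $\pi$ is a proper analytic subset of $V$, so $(*)$ contradicts Lemma~\ref{lem: w}(a).

\smallskip
{\em Step 1: comparison.} We claim that for each $\epsilon$, and all sufficiently large $j$,
\begin{equation}\label{eq: compare}
v_j\leq H_\epsilon+C_0\quad\text{on }V^\circ.
\end{equation}
The function $v_j-H_\epsilon$ attains its maximum at some $x\in V^\circ$. If the maximum exceeds $C_0$, then $H_\epsilon(x)<-C_0$ and $v_j(x)\geq\kappa\log\epsilon$. Up to a constant, $v_j$ touches $H_\epsilon$ from below at $x$. So Lemma~\ref{lem: H} gives $T_j(x)\leq C_\epsilon$ and $g(\alpha_{v_j}(x))\leq\eta/2$. For large $j$ this contradicts \eqref{eq: sub}.

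If $\cC$ is bounded below, then $p=1$, and \eqref{eq: ppsh} gives $\ddb v\geq-C\omega$. As $v\leq0$, it extends to a quasi-plurisubharmonic function on $Y$. Letting $j\to\infty$ and then $\epsilon\to0$ in \eqref{eq: compare}, we get $v\leq\kappa\log\Theta(\cdot,y)+C_y$ near any $y$ with $w(y)<\infty$. This proves $(*)$ in that case. In Steps 2 and 3 we assume that $\omega$ is K\"ahler.

\smallskip
{\em Step 2: the envelope.} Put $\vartheta=\frac\delta2\theta$ and $M=-\kappa\log\epsilon$. The function $h=\min(H_\epsilon,0)$ vanishes near $E$, so it satisfies the hypotheses of Lemma~\ref{lem: env} on $Y$. We obtain $Q=Q_\epsilon$ with $-M\leq Q\leq h$. We claim that there is a $\gamma>0$ such that, for all small $\epsilon$,
\begin{equation}\label{eq: gain}
\max_YQ_\epsilon\geq-(1-\gamma)M.
\end{equation}
In this step the constants $C$ are independent of $\epsilon$ and $j$. We may assume that $\max Q\leq-M/2$ and $M\geq4C_0$. Then the contact set $K=\{Q=h\}$ lies in $V^\circ$, and on $K$ we have $Q=H_\epsilon<-C_0$. By \eqref{eq: compare}, also $v_j\leq-M/4$ on $K$ for large $j$.

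Since $Q\in W^{2,s}$ for all finite $s$, it has a second order Taylor expansion almost everywhere, given by its weak derivatives. Lemma~\ref{lem: H}(b) shows that $\alpha+\vartheta_Q-2\delta\omega\notin\cC_q$ almost everywhere on $K$. As $\vartheta_Q\geq0$, Lemma~\ref{lem: p}(b) bounds the $p$ smallest eigenvalues of $\vartheta_Q$ with respect to $\omega$. Hence
\begin{equation}\label{eq: contact}
\vartheta_Q^q\leq C\,\vartheta_Q^{q-p+1}\wedge\omega^{p-1}\quad\text{almost everywhere on }K.
\end{equation}
The factor $\omega^{p-1}$ is what allows us to use \eqref{eq: ppsh} in a Chern-Levine-Nirenberg argument.

Fix a smooth, convex, nondecreasing function $\chi$ on $(-\infty,0]$ with $\chi=-1$ on $(-\infty,-1/4]$ and $\chi(0)=0$. Set
\[
\zeta_j=-\chi\big((v_j+\rho)/M\big).
\]
This is a $C^2$ function on $Y$ with values in $[0,1]$. It equals $1$ on $K$, and also outside the compact set $\{\rho\geq-M/4\}\subset V^\circ$. By \eqref{eq: ppsh},
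\begin{equation}\label{eq: zeta}
\ddb\zeta_j\wedge\omega^{p-1}\leq\frac CM\Big(1+\frac{T_j}j\Big)\mathbf 1_{\{\rho\geq-M/4\}}\,\omega^p.
\end{equation}
Let $\Xi=\sum_{a=0}^{q-p}\vartheta_Q^a\wedge\vartheta^{q-p-a}$. This is a closed, strongly positive current with bounded coefficients, and $\int_Y\Xi\wedge\omega^p$ does not depend on $Q$. The measure $\vartheta_Q^q$ is carried by $K$ and has mass $\int_Y\vartheta^q$. So \eqref{eq: contact} and integration by parts give
\[
\begin{aligned}
C^{-1}&\leq\int_Y\zeta_j\,\vartheta_Q^{q-p+1}\wedge\omega^{p-1}\\
&=\int_Y\zeta_j\,\vartheta^{q-p+1}\wedge\omega^{p-1}+\int_Y(Q+M)\,\ddb\zeta_j\wedge\omega^{p-1}\wedge\Xi.
\end{aligned}
\]
Since $Q+M\geq0$, we may insert \eqref{eq: zeta}. Let $j\to\infty$ with $\epsilon$ fixed. The term containing $T_j/j$ tends to zero, because the $T_j$ are bounded in $L^1_{loc}$. We obtain
\[
C^{-1}\leq\int_Y-\chi\Big(\frac{v+\rho}M\Big)\,\vartheta^{q-p+1}\wedge\omega^{p-1}+C\,\frac{\max Q+M}M.
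\]
As $v+\rho$ is finite almost everywhere, the integral tends to zero when $M\to\infty$. This proves \eqref{eq: gain}.

\smallskip
{\em Step 3: Lelong numbers.} Along a sequence $\epsilon\to0$, the functions $\hat Q_\epsilon=Q_\epsilon-\max Q_\epsilon$ converge in $L^1(Y)$ to a $\vartheta$-plurisubharmonic function $\hat Q$. Fix $y\in V^\circ$ with $w(y)<\infty$, and a coordinate ball $\{|z|\leq1\}\subset V^\circ$ centered at $y$. By the definition of $H_\epsilon$, we have $Q_\epsilon\leq H_\epsilon\leq C_y-M$ on $\{|z|\leq\sqrt\epsilon\}$. By \eqref{eq: gain}, $\hat Q_\epsilon\leq C_y+\gamma\kappa\log\epsilon$ there. Apply the three circles theorem to $\hat Q_\epsilon+C(|z|^2-1)$, which is plurisubharmonic and nonpositive for a suitable $C$. This gives
\[
\hat Q_\epsilon(z)\leq C+\frac{C_y+\gamma\kappa\log\epsilon}{\log\sqrt\epsilon}\,\log|z|,\qquad\sqrt\epsilon\leq|z|\leq1.
\]
In the limit $\hat Q\leq C+2\gamma\kappa\log|z|$. Since $\gamma\kappa$ does not depend on $y$, this proves $(*)$, and hence (i).

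\smallskip
{\em Step 4: proof of} (ii). Let $c_0=\lc([\alpha])$. We have $F_V(B|_V)\geq F(B)$ for admissible $B$, by \eqref{eq: restrict} applied to the superlevel sets of $f$. So if $\alpha_\psi$ is admissible and $\eta$ is small, \eqref{eq: maxV} gives
\begin{equation}\label{eq: easy}
\uc_V([\alpha])\geq\inf_{\Vr}F_V(\alpha_\psi-\eta\omega)\geq\min_XF(\alpha_\psi-\eta\omega).
\end{equation}
Hence $\uc_V([\alpha])\geq c_0$ for every $V$.

Since $c_0<\sup f$, the set $\cC=\{\lambda\in\Gamma:f(\lambda)>c_0\}$ is elliptic. No representative of $[\alpha]$ lies in it everywhere, so by (i) there is an obstruction $V$. Fix $\psi$ and $\eta_0>0$ such that $\alpha_\psi-\eta_0\omega$ is admissible, with $F(\alpha_\psi-\eta_0\omega)\geq-C$. For $0<t<1$ there is a bounded $\phi$ with $\alpha_\phi-\frac12t\eta_0\omega\notin\cC_q$ on $\Vr$. Thus $F_V(\alpha_\phi-t\eta_0\omega)\leq c_0$. With $\phi'=(\phi-t\psi)/(1-t)$ we have
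\[
\alpha_\phi-t\eta_0\omega=(1-t)\alpha_{\phi'}+t(\alpha_\psi-\eta_0\omega).
\]
By concavity, $F_V(\alpha_{\phi'})\leq(c_0+tC)/(1-t)$. Letting $t\to0$ gives $\uc_V([\alpha])\leq c_0$.
\end{proof}

\begin{rk}\label{rk: weak}
Step 4 uses only that $f$ is symmetric, concave and nondecreasing, and that $c_0<\sup f$.
\end{rk}

\begin{rk}
Steps 1 and 2 have relatives in the theory of $k$-subharmonic functions. Chu-McCleerey \cite{CM} show that along a given compact complex submanifold of codimension less than $k$, such a function has at worst a logarithmic pole, of constant strength. Chern-Levine-Nirenberg estimates with auxiliary plurisubharmonic functions are used in \cite{PSWZ} to prove optimal integrability.
\end{rk}

We finish with three applications. In all of them $\omega$ is K\"ahler.

\begin{ex}[Hessian quotients]\label{ex: quot}
Let $0\leq\ell<k\leq n$, and let
\[
f=\left(\frac{\binom nk^{-1}\sigma_k}{\binom n\ell^{-1}\sigma_\ell}\right)^{\frac1{k-\ell}}\quad\text{on }\ \Gamma_k=\{\sigma_1>0,\ldots,\sigma_k>0\},
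\]
where the $\sigma_i$ are the elementary symmetric functions. Let $\mathcal K_k\subset H^{1,1}(X,\R)$ be the convex cone of admissible classes. For $[\alpha]\in\mathcal K_k$ and a subvariety $V$ of codimension $r\leq\ell$, put
\[
\mu_V(\alpha)=\left(\frac{\binom kr\int_V\alpha^{k-r}\wedge\omega^{n-k}}{\binom\ell r\int_V\alpha^{\ell-r}\wedge\omega^{n-\ell}}\right)^{\frac1{k-\ell}}.
\]
By \cite[Corollary 2.20]{Col}, $\mu_X=c$ is locally concave on $\Sol\cap\mathcal K_k$. The numbers $\mu_V$ are the ones appearing in the solvability criterion of \cite{Sze,CNX,FLZZ}. The formula for $\lc$ below is close to that criterion, though we deduce it from Theorem~\ref{thm: main}. Our interest is in the inequalities it yields.

\begin{cor}\label{cor: quot}
On $\mathcal K_k$ we have $\lc=\min_{{\rm codim}\,V\leq\ell}\mu_V$. Hence this minimum is concave on all of $\mathcal K_k$; that is, for all $[\alpha],[\beta]\in\mathcal K_k$,
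\[
\min_V\mu_V(\alpha+\beta)\geq\min_V\mu_V(\alpha)+\min_V\mu_V(\beta).
\]
If moreover $[\alpha]\in\Sol$, then for every $[\beta]\in\mathcal K_k$,
\[
(k-\ell)\frac{\mu_X(\beta)}{\mu_X(\alpha)}\leq k\,\frac{\int_X\alpha^{k-1}\wedge\beta\wedge\omega^{n-k}}{\int_X\alpha^k\wedge\omega^{n-k}}-\ell\,\frac{\int_X\alpha^{\ell-1}\wedge\beta\wedge\omega^{n-\ell}}{\int_X\alpha^\ell\wedge\omega^{n-\ell}}.
\]
\end{cor}
\begin{proof}
Choose $\alpha$ admissible. If $r>\ell$, then $f_q=+\infty$ on the projection of $\Gamma_k$, and $\uc_V=+\infty$ by \eqref{eq: easy}. If $r\leq\ell$, the projection is $\Gamma_{k-r}\subset\R^q$. There $f_q$ is a standard operator, and $F_V$ is given by the formula for $\mu_V$ with the integral signs removed. Integrating over $V$ shows that $\lc\leq\mu_V$. By Theorem~\ref{thm: main}, the formula for $\lc$ follows once we prove that
\begin{equation}\label{eq: mu}
\mu_V(\alpha)\leq\uc_V([\alpha]).
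\end{equation}
The last assertion of the corollary then follows from \eqref{eq: mu} for $V=X$, together with \eqref{eq: tangent} in the direction $\beta-\alpha$.

To prove \eqref{eq: mu}, take $Y,\rho,\theta$ from Lemma~\ref{lem: res}. Fix a bounded $\phi\in C^\infty(\Vr)$, and $\delta>0$ with $\alpha-\delta\omega$ admissible. For $0<s<1$, consider on $Y$ the forms
\[
\omega_s=\omega+s\theta,\qquad\alpha_s=\alpha-\delta\omega+Ns\theta.
\]
On $X\times Y$, the form $(\alpha-\delta\omega)\oplus Ns\theta$ has eigenvalues $(\lambda(\alpha-\delta\omega),N,\ldots,N)$ with respect to $\omega\oplus s\theta$. These lie in $\Gamma_{k+q}$ for a large $N$ independent of $s$. Restricting to the graph of $\pi$, we see that $\alpha_s\in\Gamma_{k-r}$ with respect to $\omega_s$. As in Example~\ref{ex: GS}, there is then an admissible form $\alpha_s+\ddb u_s$ on $(Y,\omega_s)$ on which the operator $f_q^{(s)}$ of \eqref{eq: perturb} is a constant $c_s$. Since $f_q\leq f_q^{(s)}$, integration gives $\liminf_{s\to0}c_s\geq\mu_V(\alpha-\delta\omega)$.

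Next, uniformly in $s$, we have
\[
\tr_{\omega_s}\big(\alpha_s+\ddb\log(-\rho)\big)\leq C-C^{-1}|d\rho|_\theta^2/\rho^2.
\]
The right-hand side is negative on $U\setminus E$ for some neighborhood $U$ of $E$. Choose $M$ so that $M+\log(-\rho)>\phi-\delta\rho$ outside $U$. Let $x_s\in V^\circ$ be a minimum point of
\[
\min\{\phi-\delta\rho,\ M+\log(-\rho)\}-u_s.
\]
The inner minimum cannot equal $M+\log(-\rho)$ at $x_s$. If it did, then $x_s\in U$, and the admissible form $\alpha_s+\ddb u_s$ would have negative trace there. So $x_s$ lies in the fixed compact set $\{\phi-\delta\rho\leq M+\log(-\rho)\}\subset V^\circ$, and at $x_s$
\[
\alpha_s+\ddb u_s\leq\alpha_s+\ddb(\phi-\delta\rho)\leq\alpha_\phi+Ns\theta.
\]
By upper semicontinuity, $\limsup_{s\to0}c_s\leq\sup F_V(\alpha_\phi)$. Letting $\delta\to0$ proves \eqref{eq: mu}.
\end{proof}

\begin{rk}\label{rk: sharp}
The subvarieties cannot be omitted, since $\mu_X$ need not be concave on $\mathcal K_k$. Let $X=\mathbb P(\mathcal O\oplus\mathcal O(1,1))$ over $\mathbb P^1\times\mathbb P^1$. Let $A,B$ be the pullbacks of the two rulings and $H$ the nef tautological class, so that $H^3=2$ and $H^2A=H^2B=HAB=1$. Then
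\[
\frac{(H+tA)^3}{(H+tA)^2B}=\frac{2+3t}{1+2t}
\]
is strictly convex for $t>0$. Concavity still fails after adding a small K\"ahler class to $H$ and to $B$. The corresponding failure for convex bodies is due to Fradelizi-Giannopoulos-Meyer \cite{FGM}.

Nor is $\Sol$ convex in general. For $n=k=2$ and $\ell=1$, a K\"ahler class $\alpha$ is solvable exactly when $\alpha-\frac12\mu_X(\alpha)\omega$ is K\"ahler \cite{XC}. On the blow-up of $\mathbb P^1\times\mathbb P^1$ at a point, with exceptional curve $E$, the class $aA+bB-eE$ is K\"ahler exactly when $a,b>e>0$. Take $[\omega]=2A+2B-E$. The classes $2A+8B-E$ and $8A+2B-E$ have $\mu_X=31/19$, and are solvable. Their midpoint has $\mu_X=49/19>2$, and is not.
\end{rk}
\end{ex}

\begin{ex}[Solvability of standard equations]
Let $(f,\Gamma)$ be standard. If $f_\infty\equiv+\infty$, then every admissible class is solvable, so assume that $f_\infty$ is finite. Write $\lc^{\,\infty}$ and $\uc^{\,\infty}$ for our two functions formed with $f_\infty$ in place of $f$.

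\begin{cor}
An admissible class $[\alpha]$ lies in $\Sol$ if and only if $\uc^{\,\infty}([\alpha])>\uc([\alpha])$, and $\uc_V([\alpha])>\uc([\alpha])$ for every subvariety $V\neq X$.
\end{cor}
\begin{proof}
By the theorem of Guo-Song and Corollary~\ref{cor: GS}, solvability is equivalent to $\lc^{\,\infty}>\uc$. By Remark~\ref{rk: weak}, Theorem~\ref{thm: main}(ii) applies to $f_\infty$. Finally, $(f_\infty)_q=f_q$ for $q<n$.
\end{proof}

One might hope that the inequalities for proper subvarieties suffice, as they do for Hessian quotients and closed forms \cite{FLZZ}. In our generality this is false. Let $X=\mathbb C^2/\Lambda$ be a torus containing no curves. Choose linear coordinates so that $x={\rm Re}\,z_1$ maps $\Lambda$ onto $\mathbb Z$, and let $\omega$ be the standard flat metric. Take $f=(\lambda_1^{-3}+\lambda_2^{-3})^{-1/3}$ on $\Gamma_2$, and
\[
\alpha=N\sqrt{-1}dz_1\wedge d\bar z_1+(2-\sin^2\pi x)^{-1/3}\sqrt{-1}dz_2\wedge d\bar z_2,\qquad N>0.
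\]
By uniqueness, the potential $\phi$ of a solution would depend only on $x$. The equation becomes
\[
(N+\phi''/4)^{-3}=c^{-3}-2+\sin^2\pi x.
\]
Setting $x=0$ shows that $c^{-3}>2$, so $N+\phi''/4<|\sin\pi x|^{-2/3}$. Thus there is no solution once $N\geq\int_0^1|\sin\pi x|^{-2/3}dx$, although $X$ has no proper subvarieties.
\end{ex}

\begin{ex}[$(n-1)$-plurisubharmonic forms]
Let $n\geq3$, and let $\cC$ be the cone on which any $n-1$ eigenvalues have positive sum. This is the admissible cone of the $(n-1,n-1)$ Monge-Amp\`ere equation considered in \cite{Col}, which is not of the form $\sum_kc_k\alpha^k\wedge\omega^{n-k}=0$. Here $\cC_q=\R^q$ for $q<n-1$, so only $X$ and prime divisors can be obstructions.

Suppose that a divisor $D$ is an obstruction, with functions $\phi$ as in the definition. Let $\chi$ be smooth, concave and nondecreasing, equal to the identity on $(-\infty,M]$ and constant on $[M+1,\infty)$. Then
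\[
0=\int_D\ddb\chi(\phi-\eta\rho)\wedge\omega^{n-2}\leq\int_D\chi'\cdot(2\eta\omega-\alpha)\wedge\omega^{n-2}.
\]
Letting $M\to\infty$ and then $\eta\to0$ gives $\int_D\alpha\wedge\omega^{n-2}\leq0$. Conversely, a representative in $\cC$ makes this integral positive. So by Theorem~\ref{thm: main}(i), the class $[\alpha]$ has a representative in $\cC$ if and only if $X$ itself is not an obstruction and $\int_D\alpha\wedge\omega^{n-2}>0$ for every prime divisor $D$.
\end{ex}

\end{document}
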